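\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\S{\mathcal{S}}
\def\one{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}{Definition}

\begin{document}

\title{Sampling and reconstructing exponential sums without a frequency gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the recovery of a sum of $k$ exponentials from a few noisy samples, when the exponents are unknown, lie on no grid and may be arbitrarily close to each other. Earlier guarantees with a nearly linear number of samples assume separation or incoherence. Without such assumptions, the best bounds known to us are at least quadratic in $k$.

We show that a nearly linear number is enough. For signals of length $n$, one set of $O(k\log(2k)\log^2(en/k))$ weighted entries gives a bi-Lipschitz embedding of all such sums, damped or not. This is optimal up to the factor $\log(2k)$. An iterative projection algorithm reconstructs every signal from these entries in polynomial time, with an error proportional to the noise. For undamped sums in continuous time, we also solve the interpolation problem of Chen, Kane, Price and Song with a number of samples and operations that is linear in $k$ up to logarithmic factors. The estimate is then a piecewise exponential sum.
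\end{abstract}

\section{Introduction}

We begin with the case that is well understood. Consider a signal
\begin{equation}\label{eq:sum}
x(t)=\sum_{i=1}^k c_i\lambda_i^t,\qquad t\in[n]=\{1,\dots,n\}.
\end{equation}
If the $\lambda_i$ are $n$-th roots of unity, then $x$ has a $k$-sparse discrete Fourier transform. A random set of $k\operatorname{polylog}n$ entries then preserves the distances between all such signals, and they can be recovered stably in polynomial time \cite{CT,RV}.

Physical frequencies do not lie on a grid. For general $\lambda_i$, Prony's method recovers $x$ from $2k$ consecutive exact values, but it is unstable. Guarantees closer to those of compressed sensing come with restrictions on the signal. Atomic norm minimisation \cite{TBSR}, spectral hard thresholding \cite{DB} and the continuous sparse Fourier transform \cite{PS} assume a gap between the frequencies. Hankel matrix completion \cite{CC} assumes incoherence.

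Without a gap the frequencies cannot be identified stably \cite{Moitra}, but one can still ask for the signal. Chen, Kane, Price and Song \cite{CKPS} posed this problem in the following form. We may evaluate $f+g$ at points of $[0,1]$, where $f$ is a sum of $k$ exponentials with real frequencies in $[-B,B]$ and $g$ is arbitrary noise. We want an estimate with
\begin{equation}\label{eq:goal}
\|\tilde f-f\|_{L^2}\le C\|g\|_{L^2}+\epsilon\|f\|_{L^2}.
\end{equation}
Write $\tilde O$ to hide logarithmic factors in $k$, $B$ and $1/\epsilon$. The algorithm of \cite{CKPS} uses a large power of $k$ samples. Chen and Price \cite{CP} obtained $\tilde O(k^4)$ samples with exponential running time. Song, Sun, Weinstein and Zhang \cite{SSWZ} obtained $\tilde O(k^4)$ samples in time $\tilde O(k^{4\omega})$, where $\omega$ is the matrix multiplication exponent. A 2026 preprint \cite{CCSW}, which we quote from memory, gives $\tilde O(k^2)$ samples in exponential time and $\tilde O(k^{3.75})$ in polynomial time. These works leave open whether $\tilde O(k)$ samples suffice, even with unlimited computation.

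Our starting point is Blumensath's theorem on unions of subspaces \cite{Blu}. It says that gradient steps alternating with projections recover any signal in such a union, finite or not, provided that the sampling operator is bi-Lipschitz on it with good constants. Exponential sums form an infinite union of subspaces, but both ingredients are missing for them. We need a bi-Lipschitz operator with few samples, and a projection that can be computed. We supply both and obtain the following results.
\begin{enumerate}
\item There is a set of $O(k\log(2k)\log^2(en/k))$ entries from which an iterative projection algorithm stably recovers every signal \eqref{eq:sum} in polynomial time (Theorem \ref{thm:main} and Section \ref{sec:discrete}). The set depends neither on the signal nor on the accuracy. Bi-Lipschitz sampling requires $\Omega(k\log^2(n/k))$ entries (Theorem \ref{thm:lower}).
\item In continuous time, $O(k\log^3(2k)\log(2k+B))$ samples suffice for an estimate with at most $k$ frequencies (Theorem \ref{thm:cont}).
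\item The guarantee \eqref{eq:goal} can be met with $\tilde O(k)$ samples and $\tilde O(k)$ operations by a piecewise estimate (Theorem \ref{thm:fast}).
\end{enumerate}

We borrow two further ideas. Denoising a fully observed signal by fitting a filter that reproduces it is due to Nemirovski and his collaborators \cite{Nem,OHJN}, and filters with the properties in Lemma \ref{lem:filter} were obtained, up to constants, by Ostrovskii \cite{Ost}. The use of one approximate projection for the gradient and another for the iterate follows Hegde, Indyk and Schmidt \cite{HIS}. What we add is the connection to sampling. After windowing, both an exponential sum and the error left by a fitted filter are compressible on an ordinary Fourier grid, and this is enough to make the iteration contract.

\subsection{Exponential sums as a union of subspaces}

Call a subspace $V\subset\C^{\Z}$ shift invariant if $x(\cdot+s)\in V$ for all $x\in V$ and $s\in\Z$. For $1\le k\le n$, our model is
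\begin{equation}
\A_k=\bigcup\big\{V|_{[n]}: V\text{ is shift invariant},\ \dim V\le k\big\}.
\end{equation}
It contains all sums \eqref{eq:sum} with $\lambda_i\in\C\setminus\{0\}$, as well as the exponential polynomials that arise when nodes collide. Note that $\A_k-\A_k\subset\A_{2k}$. For $x\in\A_k$ we fix a space $V$ and an extension of $x$ in $V$, which we also call $x$.

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. The norm $\|\cdot\|$ is Euclidean, and $\|\cdot\|_W$ is taken over the integers in an interval $W$. A finitely supported sequence $w$ has the transform $\hat w(\theta)=\sum_tw(t)e^{-2\pi i\theta t}$. On $\Z_M=\Z/M\Z$ we write $\F$ for the unitary Fourier transform. We call $v\in\C^{\Z_M}$ \emph{$K$-sparse} if $\F v$ has at most $K$ non-zero entries. The map $H_K$ keeps the $K$ largest Fourier coefficients.

\subsection{Windows and the sampling operator}

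An operator $\Phi$ is \emph{bi-Lipschitz} on $\A_k$, with constants $0<\alpha\le\beta$, if
\begin{equation}
\alpha\|x\|^2\le\|\Phi x\|^2\le\beta\|x\|^2\qquad\text{for all }x\in\A_k-\A_k.
\end{equation}
Elements of $\A_k$ can concentrate near the ends of $[n]$, so we use windows that shrink towards the ends. For $j\in\Z$ let $h_j=2^{-|j|-1}(n+1)$. Put $a_j=h_j$ for $j\le0$ and $a_j=n+1-h_j$ for $j\ge0$. The window $\omega_j$ vanishes outside $W_j=(a_{j-1},a_{j+1})$, and for $t=(1-s)a_j+sa_{j+1}$ with $0\le s\le1$ we set
\[
\omega_j(t)=\cos(\pi s/2),\qquad \omega_{j+1}(t)=\sin(\pi s/2).
\]
Then $\sum_j\omega_j^2=1$ on $[n]$, the window $\omega_j$ is $(\pi/h_j)$-Lipschitz, and $W_j$ has length at most $3h_j/2$. Windows with $h_j\le1/2$ contain no integer and are discarded. There remain $J=O(\log(en))$ windows.

Let $W_j'$ and $W_j''$ be $W_j$ enlarged on each side by $h_j/8$ and $h_j/4$. Each point of $W_j''$ lies in $(0,n+1)$, at a distance between $h_j/4$ and $9h_j/4$ from the nearer end. A point therefore belongs to at most eight of these intervals, so that
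\begin{equation}\label{eq:overlap}
\sum_j\|z\|_{W_j''}^2\le8\|z\|^2\qquad(z\in\C^n).
\end{equation}

Let $M_j$ be the power of two in $[4h_j,8h_j)$. We regard a sequence supported in $W_j$ as a vector on $\Z_{M_j}$ by periodisation. The map $Uz=(\omega_jz)_j$ is then an isometry. In each $\Z_{M_j}$ choose points $t_{j,1},\dots,t_{j,m_j}$, and define
\begin{equation}
A_jv=\sqrt{M_j/m_j}\,\big(v(t_{j,i})\big)_{i\le m_j},\qquad A=\bigoplus_jA_j,\qquad\Phi=AU.
\end{equation}
Each coordinate of $\Phi z$ is either zero or a known multiple of one entry of $z$. We only ask for the usual restricted isometry property on each grid.

\begin{mydef}
The sampling points satisfy condition $R(K,\delta)$ if, for every $j$ and every $2K$-sparse $v\in\C^{\Z_{M_j}}$,
\[
(1-\delta)\|v\|^2\le\|A_jv\|^2\le(1+\delta)\|v\|^2.
\]
\end{mydef}

We recall a standard consequence. Sort the Fourier coefficients of a vector $v$ by decreasing modulus and split them into groups of $K$. The Euclidean norm of each group after the first is at most $K^{-1/2}$ times the $\ell_1$ norm of the preceding group. Thus $\|v-H_Kv\|\le K^{-1/2}\|\F v\|_1$, and $v$ is a sum of $K$-sparse vectors whose norms add up to at most
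\[
[v]=\|v\|+K^{-1/2}\|\F v\|_1.
\]
Under $R(K,\delta)$, the compression of $A_j^*A_j-I$ to any $2K$ frequencies has norm at most $\delta$. Hence, for all $v$ and all $K$-sparse $u$,
\begin{equation}\label{eq:rip}
\big|\|A_jv\|^2-\|v\|^2\big|\le\delta[v]^2,\qquad
\big|\langle(A_j^*A_j-I)v,u\rangle\big|\le\delta[v]\,\|u\|.
\end{equation}

\subsection{Filters and a relaxed projection}\label{sec:proj}

A nearest point of $\A_k$ need not exist, and searching for one is a non-convex problem. We replace the unknown subspace by a filter from a convex set. For $L\ge1$, let $\G_L$ consist of the sequences
\begin{equation}
\varphi(s)=\frac1L\sum_{a-b=s}X_{ab},\qquad X\in\C^{L\times L},\quad0\preceq X\preceq I,\quad\operatorname{tr}X\le k.
\end{equation}

\begin{lem}\label{lem:filter}
Every $\varphi\in\G_L$ is supported in $|s|\le L-1$ and satisfies $0\le\hat\varphi\le1$ and $\|\varphi\|^2\le\varphi(0)\le k/L$. For each shift invariant $V$ with $\dim V\le k$ there is a $\varphi_V\in\G_L$ such that $\varphi_V*x=x$ for all $x\in V$.
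\end{lem}
\begin{proof}
We have $\hat\varphi(\theta)=u^*Xu\in[0,1]$ for the unit vector $u=L^{-1/2}(e^{2\pi i\theta b})_{b\in[L]}$. It follows that
\[
\|\varphi\|^2=\int_0^1\hat\varphi^2\le\int_0^1\hat\varphi=\varphi(0)=\frac{\operatorname{tr}X}{L}.
\]
To obtain $\varphi_V$, let $X$ be the orthogonal projector onto $V|_{[L]}$. For $x\in V$, this projector fixes each vector $(x(t-a+b))_{b\in[L]}$, whose $a$-th entry is $x(t)$. Therefore
\[
(\varphi_V*x)(t)=\frac1L\sum_a\sum_bX_{ab}\,x(t-a+b)=x(t).\qedhere
\]
\end{proof}

Put $L_j=\lceil h_j/8\rceil$. A filter in $\G_{L_j}$ has radius less than $h_j/8$. Its output on $W_j$ depends only on its input on $W_j'$, and its output on $W_j'$ depends only on its input on $W_j''$. Given $z\in\C^n$ and a tolerance $\zeta\ge0$, choose $\varphi_j\in\G_{L_j}$ with
\begin{equation}\label{eq:fit}
\|z-\varphi_j*z\|_{W_j'}\le\min_{\varphi\in\G_{L_j}}\|z-\varphi*z\|_{W_j'}+\zeta.
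\end{equation}
The \emph{relaxed projection} of $z$ is
\begin{equation}
P(z)=\big(\omega_j\cdot(\varphi_j*z)\big)_j.
\end{equation}
Problem \eqref{eq:fit} minimises a convex function over an explicit, bounded, full dimensional set of Hermitian matrices. For $\zeta>0$ the ellipsoid method solves it in time polynomial in $n$ and $\log(2+\|z\|/\zeta)$.

The next lemma brings us back to the grid.

\begin{lem}\label{lem:window}
For $\varphi\in\G_{L_j}$ and finitely supported $w$,
\[
\big\|\F\big(\omega_j\cdot(\varphi*w)\big)\big\|_1\le C\sqrt k\,\|w\|.
\]
\end{lem}
\begin{proof}
Write $M=M_j$ and $v_\theta(t)=\omega_j(t)e^{2\pi i\theta t}$. Fourier inversion and the Cauchy--Schwarz inequality give
\[
\omega_j\cdot(\varphi*w)=\int_0^1\hat\varphi(\theta)\hat w(\theta)v_\theta\,d\theta,\qquad
\int_0^1|\hat\varphi\hat w|\le\sqrt{k/L_j}\,\|w\|.
\]
Since $M\le64L_j$, it suffices to prove $\|\F v_\theta\|_1\le C\sqrt M$.

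Adding a multiple of $1/M$ to $\theta$ permutes the entries of $\F v_\theta$, so we may assume $|\theta|\le1/M$. Then $|v_\theta|\le1$, and consecutive values differ by at most $\pi/h_j+2\pi/M\le10\pi/M$. This remains true after periodisation, because $3h_j/2+1\le M$. Apply Parseval's identity to $v_\theta$ and to its cyclic difference, and use $|e^{2\pi i\xi/M}-1|\ge4|\xi|/M$ for $|\xi|\le M/2$. This yields
\[
\sum_{-M/2<\xi\le M/2}(1+\xi^2)|\F v_\theta(\xi)|^2\le CM.
\]
As $\sum_\xi(1+\xi^2)^{-1}\le C$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The least squares solution}

We first determine what can be achieved when computation is not an issue.

\begin{thm}\label{thm:embed}
If $R(K,\delta)$ holds with $K\ge k$, then
\[
\big|\|\Phi x\|^2-\|x\|^2\big|\le C\delta\|x\|^2\qquad\text{for all }x\in\A_{2k}.
\]
\end{thm}
\begin{proof}
Use Lemmas \ref{lem:filter} and \ref{lem:window} with $2k$ in place of $k$. We have $\omega_jx=\omega_j\cdot(\varphi_V*(x\one_{W_j'}))$, and hence $[\omega_jx]\le C\|x\|_{W_j'}$. By \eqref{eq:rip},
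\begin{equation}\label{eq:local}
\big|\|A_j(\omega_jx)\|^2-\|\omega_jx\|^2\big|\le C\delta\|x\|_{W_j'}^2.
\end{equation}
Now sum over $j$ and apply \eqref{eq:overlap}.
\end{proof}

For small $\delta$, the operator $\Phi$ is thus bi-Lipschitz on $\A_k$. As in \cite{Blu}, this makes least squares stable. Let $y=\Phi x+e$ with $x\in\A_k$, and let $x_{opt}$ minimise $\|y-\Phi x'\|$ over $x'\in\A_k$ up to a tolerance $\zeta$. Then
\begin{equation}\label{eq:ls}
\|x-x_{opt}\|\le\frac{\|y-\Phi x\|+\|y-\Phi x_{opt}\|}{\sqrt\alpha}\le\frac{2\|e\|+\zeta}{\sqrt\alpha}.
\end{equation}

Our construction takes a separate set of samples in each window. The following lower bound shows that the resulting logarithmic factor is necessary.

\begin{thm}\label{thm:lower}
Let $k\ge2$. Suppose that an operator $\Phi$, each of whose $m$ coordinates is a multiple of one entry of the signal, is bi-Lipschitz on $\A_k$ with $\beta/\alpha\le\kappa$. If $n\ge C_\kappa k$, then $m\ge c_\kappa k\log^2(n/k)$. The constants depend only on $\kappa$.
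\end{thm}
\begin{proof}
Normalise so that $\alpha=1$. Take an integer $h$ with $4k\le h\le n/2$ and a $k$-sparse unit vector $v$ on $\Z_h$, extended periodically. The signals $x_\gamma(t)=e^{-\gamma t/h}v(t)$ lie in $\A_k$. Summing over periods shows that $\|x_\gamma\|^2\le2$ for $\gamma\ge1/2$.

Let $x=x_1-x_2$. Then $|x|\le|x_1|$ everywhere and $|x|\ge|v|/10$ on $(h,2h]$. Hence $1/100\le\|\Phi x\|^2\le2\kappa$. For any $R>1$ we also have
\[
|x(t)|\le|x_1(t)|/R\quad(t\le h/R),\qquad|x(t)|\le e^{-R/2}|x_{1/2}(t)|\quad(t>Rh).
\]
The samples outside $(h/R,Rh]$ therefore contribute at most $2\kappa(R^{-2}+e^{-R})$ to $\|\Phi x\|^2$. Fix an integer $R=R(\kappa)$ that makes this at most $1/200$. The $m_h$ samples inside $(h/R,Rh]$ then define a linear map of $v$, which sends $k$-sparse unit vectors to vectors with squared norm in $[1/200,2\kappa]$.

Put $s=\lfloor k/2\rfloor$. There are at least $(h/4s)^{s/2}$ subsets of $\Z_h$ of size $s$ whose pairwise intersections have size less than $s/2$ \cite[Lemma 10.12]{FR}. Their normalised indicators, taken as Fourier coefficients, give $s$-sparse unit vectors at mutual distance at least $1$. The images are $200^{-1/2}$-separated and lie in the ball of radius $\sqrt{2\kappa}$ in $\C^{m_h}$. Comparing volumes gives $m_h\ge c_\kappa k\log(h/k)$.

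Finally, let $h$ run over the powers of $R^2$ between $\sqrt{nk}$ and $n/2$. There are at least $c_\kappa\log(n/k)$ of these, their intervals $(h/R,Rh]$ are disjoint, and each has $\log(h/k)\ge\frac12\log(n/k)$.
\end{proof}

\section{Iterative projection for exponential sums}

We now attain the accuracy \eqref{eq:ls}, up to a constant, in polynomial time. Start with $z^0=0$ and iterate
\begin{equation}\label{eq:alg}
u^\ell=P(z^\ell),\qquad z^{\ell+1}=U^*\Big(u^\ell+H_K\big(A^*(y-Au^\ell)\big)\Big).
\end{equation}
Here $P$ is the relaxed projection of Section \ref{sec:proj}, and $H_K$ acts on each window separately. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C_1$ with the following property. Suppose that $R(K,\delta)$ holds with $K\ge C_1k$ and $\delta\le1/66$. Then, for every $x\in\A_k$ and every $y=\Phi x+e$, the iterates \eqref{eq:alg} satisfy
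\begin{equation}\label{eq:main}
\|x-z^\ell\|\le2^{-\ell}\|x\|+8\|e\|+\zeta\sqrt J.
\end{equation}
\end{thm}

An error of $8\|e\|+\epsilon$ is therefore reached in time polynomial in $n$ and $\log(2+(\|x\|+\|e\|)/\epsilon)$. The bound involves no property of the nodes or the amplitudes.

In \cite{Blu}, the projection keeps the error in the difference set of the model, where the sampling operator is well behaved. Our projection does not return a point of the model. The following lemma shows that it still leaves an error on which the sampling operator is well behaved.

\begin{lem}\label{lem:proj}
Let $x\in\A_k$ and $z\in\C^n$. Put $r_j=\omega_jx-P(z)_j$ and $\eta_j=\|z-x\|_{W_j''}+\zeta$. Then, with an absolute constant $C_2$,
\[
\|r_j\|\le2\eta_j,\qquad\|\F r_j\|_1\le C_2\sqrt k\,\eta_j.
\]
\end{lem}
\begin{proof}
Let $w=(z-x)\one_{W_j''}$, and let $\varphi_V\in\G_{L_j}$ be the filter of Lemma \ref{lem:filter} for a space $V$ that contains $x$. Every $\varphi\in\G_{L_j}$ satisfies $\|w-\varphi*w\|\le\|w\|$, because $0\le\hat\varphi\le1$. Comparing $\varphi_j$ with $\varphi_V$ in \eqref{eq:fit} gives
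\begin{equation}\label{eq:res}
\|z-\varphi_j*z\|_{W_j'}\le\|w-\varphi_V*w\|_{W_j'}+\zeta\le\eta_j.
\end{equation}
Since $r_j=\omega_j\cdot(x-\varphi_j*z)$, the first claim follows from the triangle inequality.

Now consider $d=x-\varphi_j*x$. On $W_j'$ it equals $(z-\varphi_j*z)-(w-\varphi_j*w)$, so \eqref{eq:res} gives $\|d\|_{W_j'}\le2\eta_j$. Moreover, $d$ is a linear combination of shifts of $x$. Hence $d\in V$ and $d=\varphi_V*d$, whichever filter $\varphi_j$ was selected. On $W_j$ we can therefore write
\[
x-\varphi_j*z=d-\varphi_j*w=\varphi_V*(d\one_{W_j'})-\varphi_j*w.
\]
The second claim follows by applying Lemma \ref{lem:window} to both terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C_1=(66C_2)^2$ and apply Lemma \ref{lem:proj} to $z=z^\ell$. This gives
\[
K^{-1/2}\|\F r_j\|_1\le\eta_j/66,\qquad[r_j]\le3\eta_j.
\]
The gradient in window $j$ is $p_j=A_j^*(y_j-A_ju_j^\ell)=A_j^*A_jr_j+A_j^*e_j$. By \eqref{eq:rip} and $R(K,\delta)$, the restriction of $\F(p_j-r_j)$ to any set of at most $K$ frequencies has norm at most
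\[
b_j=3\delta\eta_j+\sqrt{1+\delta}\,\|e_j\|.
\]

Write $p=\F p_j$ and $r=\F r_j$. Let $S$ and $T$ index the $\min(K,M_j)$ largest entries of $p$ and of $r$. Then
\[
\|r_{T\setminus S}\|\le\|p_{T\setminus S}\|+b_j\le\|p_{S\setminus T}\|+b_j\le\|r_{T^c}\|+2b_j.
\]
Since $\|r_{T^c}\|\le\eta_j/66$, we obtain
\begin{align*}
\|r_j-H_Kp_j\|&\le\|(r-p)_S\|+\|r_{T\setminus S}\|+\|r_{T^c}\|\\
&\le3b_j+2\eta_j/66\ \le\ \eta_j/6+4\|e_j\|.
\end{align*}

Because $U^*U=I$, we have $x-z^{\ell+1}=U^*\big((r_j-H_Kp_j)_j\big)$. By \eqref{eq:overlap},
\[
\Big(\sum_j\eta_j^2\Big)^{1/2}\le3\|x-z^\ell\|+\zeta\sqrt J.
\]
Using $\|U^*\|=1$, we conclude that
\[
\|x-z^{\ell+1}\|\le\tfrac12\|x-z^\ell\|+4\|e\|+\tfrac16\zeta\sqrt J.
\]
Iterating this inequality from $z^0=0$ proves \eqref{eq:main}.
\end{proof}

\subsection{A remark on the error term}

If the sampled signal is $x+g$, where $g$ is noise or model error, then $e=\Phi g$. This can be much larger than $\|g\|$ when $g$ is concentrated on the sampled entries. However, the random operators below satisfy $\E\|\Phi g\|^2=\|g\|^2$. For each fixed $g$, Markov's inequality then gives $\|e\|\le4\|g\|$ with probability at least $15/16$. The reconstruction error is thus within a constant factor of the distance from the signal to the model.

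\section{Examples of sampling schemes}

We first verify the condition $R(K,\delta)$ for discrete signals. We then treat the continuous problem \eqref{eq:goal}, first with regard to the number of samples and then with regard to running time.

\subsection{Damped exponentials in one or more variables}\label{sec:discrete}

We use two known results on $s$-sparse vectors, for $0<\delta<1$.
\begin{itemize}
\item[(a)] On an abelian group of order $M$, a sample of $m\ge C\delta^{-2}s\log^2(2s/\delta)\log(eM)$ independent uniform points has restricted isometry constant at most $\delta$, with probability at least $1-2\exp(-c\delta^2m/s)$ \cite{BDJR}. This refines \cite{HR}.
\item[(b)] On $\Z_M$ with $M\ge s$, there exists a set of at most $C_\delta s\log(2s)\log(eM/s)$ points with restricted isometry constant at most $\delta$ \cite{BIK}.
\end{itemize}
Take $K$ to be a large multiple of $k$ and $\delta$ a small constant. The windows with $M_j<2K$ can be sampled completely at a total cost of $O(k)$, and there are $O(\log(en/k))$ other windows. By (b), Theorems \ref{thm:embed} and \ref{thm:main} apply to a set of
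\begin{equation}
O\big(k\log(2k)\log^2(en/k)\big)
\end{equation}
entries. This is within a factor $O(\log(2k))$ of Theorem \ref{thm:lower}.

Result (a) gives a random construction, which also works in $d$ variables. There, $\A_k$ is the union of the restrictions to $[n]^d$ of all shift invariant subspaces of $\C^{\Z^d}$ of dimension at most $k$.

\begin{cor}\label{cor:random}
Fix $d\ge1$. There is a random operator $\Phi$ that reads at most $C_dk\log^2(2k)\log^{d+1}(en)$ entries and satisfies $\E\|\Phi g\|^2=\|g\|^2$ for every $g$. With probability at least $0.99$, it is bi-Lipschitz on $\A_k$ with $\alpha=0.9$ and $\beta=1.1$, and \eqref{eq:main} holds for all $x\in\A_k$ and all $e$, where $J$ is the number of windows.
\end{cor}
\begin{proof}
Let $d=1$ and $m_0=\lceil Ck\log^2(2k)\log(en)\rceil$. If $M_j\le m_0$, sample all of $\Z_{M_j}$. Otherwise, draw $m_0$ independent uniform points. In both cases $\E A_j^*A_j=I$. For large $C$, result (a) and a union bound give $R(K,\delta)$ with probability at least $0.99$. Now apply Theorems \ref{thm:embed} and \ref{thm:main}.

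For $d>1$, use the $O_d(\log^d(en))$ tensor products of the windows, on the products of the corresponding cyclic groups. Index the matrix $X$ by the box $[L_{j_1}]\times\dots\times[L_{j_d}]$, and let $L$ be the size of this box. The proof of Lemma \ref{lem:filter} is unchanged. In Lemma \ref{lem:window}, the vector $v_\theta$ is a tensor product, so the constant becomes $C^d$. The constant in \eqref{eq:overlap} becomes $8^d$. The dimension enters nowhere else, so both theorems hold once $\delta$ and $k/K$ are small enough in terms of $d$. Sample as before, with $C_d$ in place of $C$.
\end{proof}

\subsection{Sparse signals in continuous time}

Let $\S_{k,B}$ be the set of functions $f(\tau)=\sum_{l=1}^kc_le^{2\pi i\nu_l\tau}$ on $[0,1]$ with $\nu_l\in[-B,B]$. Norms of functions are taken in $L^2[0,1]$. We use the known inequality \cite{Kos,Erd}
\begin{equation}\label{eq:nik}
\sup_{[0,1]}|f|\le Ck\|f\|\qquad(f\in\S_{k,B}).
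\end{equation}
For an offset $u\in[0,1]$, define $f_u\in\C^n$ by $f_u(t)=n^{-1/2}f((t-u)/n)$. If $u$ is uniform, then $\E\|g_u\|^2=\|g\|^2$ for every $g\in L^2[0,1]$. In the other direction, $(Ez)(\tau)=\sqrt n\,z(\lceil n\tau\rceil)$ defines an isometry $E:\C^n\to L^2[0,1]$.

\begin{lem}\label{lem:grid}
If $f\in\S_{k,B}$, then $f_u\in\A_k$ and $\|f-Ef_u\|\le C(B+k^2)\|f\|/n$.
\end{lem}
\begin{proof}
The first claim is immediate. Let $D$ be differentiation on the span of the exponentials of $f$, with the inner product of $L^2[0,1]$. Integration by parts gives $\langle(D+D^*)v,v\rangle=|v(1)|^2-|v(0)|^2$. So $D+D^*$ has rank at most two and, by \eqref{eq:nik}, Frobenius norm at most $Ck^2$.

In a Schur basis, $D=\Lambda+N$, where $\Lambda$ is diagonal with entries $2\pi i\nu_l$ and $N$ is strictly upper triangular. Then $N+N^*=D+D^*$, so $N$ also has Frobenius norm at most $Ck^2$. It follows that $\|f'\|\le(2\pi B+Ck^2)\|f\|$. The Cauchy--Schwarz inequality on each cell of length $1/n$ gives $\|f-Ef_u\|\le\|f'\|/n$.
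\end{proof}

\begin{thm}\label{thm:cont}
There is a random operator $\Psi$, consisting of
\[
O\big(k\log^3(2k)\log(2k+B)\big)
\]
weighted point evaluations, such that $\E\|\Psi g\|^2\le\|g\|^2$ for all $g\in L^2[0,1]$ and, with probability at least $0.99$,
\[
\tfrac12\|f\|^2\le\|\Psi f\|^2\le2\|f\|^2\qquad\text{for all }f\in\S_{2k,B}.
\]
For fixed $f\in\S_{k,B}$ and $g$, a least squares fit $\tilde f\in\S_{k,B}$ to $\Psi(f+g)$, with tolerance $\zeta$, satisfies $\|\tilde f-f\|\le C(\|g\|+\zeta)$ with probability at least $0.9$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:grid}, we can choose $n=O(B+k^2)$ so that $\|f_u\|$ is within one per cent of $\|f\|$ for all $f\in\S_{2k,B}$. Draw $u$ uniformly and, independently, draw $\Phi$ from Corollary \ref{cor:random}. Define $\Psi f$ by deleting from $\Phi f_u$ all windows with $h_j<c_0n/k^2$, where $c_0$ is a small constant. Only $O(\log(2k))$ windows remain. This gives the number of samples, and the bound on the expectation is clear.

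For the deleted windows, the intervals $W_j'$ together contain at most $6c_0n/k^2$ integers. By \eqref{eq:nik}, each entry of $f_u$ has squared modulus at most $Ck^2\|f\|^2/n$. By \eqref{eq:local} and \eqref{eq:overlap}, the deleted windows thus contribute at most $Cc_0\|f\|^2$ to $\|\Phi f_u\|^2$. A small $c_0$ gives the two-sided bound. The last claim follows from the calculation \eqref{eq:ls} and Markov's inequality.
\end{proof}

\subsection{Interpolation in nearly linear time}

The least squares fit in Theorem \ref{thm:cont} is not efficient, and the iteration \eqref{eq:alg} takes time polynomial in the grid size. When the number of samples may depend logarithmically on $\epsilon$, as is allowed in \eqref{eq:goal}, the same filters give a much faster method. We count arithmetic operations and evaluations of elementary functions at unit cost.

We use the sparse Fourier transform of Hassanieh, Indyk, Katabi and Price \cite{HIKP}. Let $M$ be a power of two and let $v\in\C^{\Z_M}$. With $O(K\log M\log(M/\epsilon))$ queries and operations, their algorithm lists the non-zero Fourier coefficients of a vector $v'$ that satisfies, with probability at least $2/3$,
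\begin{equation}\label{eq:sfft}
\|v-v'\|\le2\|v-H_Kv\|+\epsilon\|v\|.
\end{equation}
When $K$ is comparable to $M$ or larger, an ordinary fast Fourier transform does the same.

\begin{thm}\label{thm:fast}
Let $f\in\S_{k,B}$, $g\in L^2[0,1]$ and $0<\epsilon\le1/2$. Given $k$, $B$, $\epsilon$ and access to the values of $f+g$, a randomised algorithm achieves \eqref{eq:goal} with probability at least $0.9$, using
\[
O\big(k\log^4(k/\epsilon)\log^2((k+B)/\epsilon)\big)
\]
samples and operations. The estimate is $\tilde f=Ez$, where $z$ is given on each of $O(\log(k/\epsilon))$ intervals by a sum of $O(k\log(1/\epsilon))$ exponentials.
\end{thm}

The proof needs a smoother window. For an integer $q\ge1$, define on $\Z_M$
\[
\psi(t)=\sum_{q/2<l\le q}\binom ql\cos^{2l}(\pi t/M)\sin^{2(q-l)}(\pi t/M).
\]
Its frequencies lie in $[-q,q]$, and it can be evaluated in $O(q)$ operations. It is a binomial tail probability, so $0\le\psi\le1$, and Hoeffding's inequality gives
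\begin{equation}\label{eq:psi}
\psi\ge1-e^{-q/8}\ \text{ for }|t|\le M/6,\qquad\psi\le e^{-q/8}\ \text{ for }M/3\le|t|\le M/2.
\end{equation}

\begin{lem}\label{lem:sparse}
Let $x$ belong to a shift invariant space $V$ with $\dim V\le k$. Let $v$ be its restriction to $(-M/2,M/2]$, regarded as a vector on $\Z_M$. Then $\psi v$ is within $2e^{-q/8}\|v\|$ of an $80kq$-sparse vector.
\end{lem}
\begin{proof}
Let $L=\lceil M/(8q)\rceil$ and $\varphi=\varphi_V\in\G_L$. Define $v_1$ by $\F v_1(\xi)=\hat\varphi(\xi/M)^q\,\F v(\xi)$. The $q$-fold convolution power of $\varphi$ reproduces $x$ and has radius less than $M/8$. Hence $v_1(t)=v(t)$ for $|t|\le M/3$. Also $\|v-v_1\|\le\|v\|$, so \eqref{eq:psi} gives $\|\psi v-\psi v_1\|\le e^{-q/8}\|v\|$.

Obtain $v_2$ from $v_1$ by keeping the frequencies with $\hat\varphi(\xi/M)>1/2$. Then $\|v_1-v_2\|\le2^{-q}\|v\|$, so $\psi v_2$ is close enough to $\psi v$.

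It remains to count the frequencies of $\psi v_2$. Each lies within cyclic distance $q$ of a frequency of $v_2$. Bernstein's inequality, applied to $\hat\varphi-1/2$, gives $|\hat\varphi'|\le\pi(L-1)<\pi M/(8q)$. Every frequency $\xi$ of $\psi v_2$ therefore has $\hat\varphi(\xi/M)>1/2-\pi/8>1/10$. Since $\hat\varphi\ge0$ and $\sum_{\xi\in\Z_M}\hat\varphi(\xi/M)=M\varphi(0)\le8kq$, there are at most $80kq$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fast}]
Let $n$ be the least power of two that is at least $16(B+k^2)/\epsilon^2$. Let $M_0$ be the largest power of two that is at most $\epsilon^2n/k^2$, so that $8\le M_0\le n/4$. Draw $u$ uniformly. With probability at least $0.95$ we have $\|g_u\|^2\le20\|g\|^2$. By Lemma \ref{lem:grid} and \eqref{eq:nik}, both $\|f-Ef_u\|$ and the norm of $f_u$ outside $(M_0,n-M_0]$ are at most $C\epsilon\|f\|$. We set $z=0$ outside this interval.

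For each power of two $M$ with $M_0\le M\le n/4$, divide each of $(M,2M]$ and $(n-2M,n-M]$ into four equal intervals. This partitions $(M_0,n-M_0]$ into $Q=O(\log(k/\epsilon))$ intervals $I=(b-M/8,b+M/8]$. The enlarged intervals $I'=(b-M/2,b+M/2]$ lie in $(0,n]$, and each point belongs to at most $16$ of them.

Take $q=\lceil8\log(1/\epsilon)\rceil$ and $K=80kq$. On each $I'$, apply the algorithm \eqref{eq:sfft} to $\psi(\cdot-b)(f_u+g_u)$. Repeat it $O(\log Q)$ times, and select the output that is the centre of the smallest ball containing more than half of the outputs. With probability at least $0.95$, a majority of the runs succeeds on every interval. The selected outputs then satisfy \eqref{eq:sfft} with the right-hand side multiplied by three.

By Lemma \ref{lem:sparse}, there is a $K$-sparse $v_0$ within $2\epsilon\|f_u\|_{I'}$ of $\psi(\cdot-b)f_u$. The selected output $v'$ therefore satisfies
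\[
\|H_Kv'-v_0\|\le2\|v'-v_0\|\le C\big(\|g_u\|_{I'}+\epsilon\|f_u\|_{I'}\big).
\]
Define $z=H_Kv'$ on $I$. By \eqref{eq:psi}, $\|v_0-f_u\|_I\le3\epsilon\|f_u\|_{I'}$. Summing squares over the intervals gives
\[
\|Ez-f\|\le C\|g\|+C\epsilon\|f\|,
\]
and dividing $\epsilon$ by a constant gives \eqref{eq:goal}.

There are $O(Q\log Q)$ runs, each with $O(kq\log^2n)$ queries, and a query costs $O(q)$ operations. The selection step works on the lists of Fourier coefficients and fits within the stated bound.
\end{proof}

If a single exponential sum is required, the algorithm of \cite{CKPS} or \cite{SSWZ} can be run on the known function $\tilde f$. This gives their form of output, with the guarantee \eqref{eq:goal} and their polynomial running time, and it takes no further samples. We note that their sample bounds have one factor $\log B$, as does Theorem \ref{thm:cont}, whereas Theorem \ref{thm:fast} has two.

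\section{Conclusion}

A frequency gap is not needed in order to reconstruct a sum of $k$ exponentials from a nearly linear number of noisy samples. The restricted isometry property on ordinary Fourier grids implies a bi-Lipschitz embedding of the whole infinite union of subspaces. Under the same condition, iterative projection converges when the exact projection is replaced by a convex filter fit. In continuous time, both the number of samples and the running time can be made linear in $k$ up to logarithmic factors.

Two questions remain. Our upper and lower bounds for bi-Lipschitz sampling of $\A_k$ differ by a factor $\log(2k)$, which is inherited from the problem on the grid. Also, our efficient algorithms estimate the signal without returning a sum of only $k$ exponentials. Theorem \ref{thm:cont} shows that a nearly linear number of samples determines such a sum, but we do not know how to find it in polynomial time.

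\end{document}
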